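\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Cov}{\mathcal{N}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ind}{index}

\title{A Sard theorem for singular minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

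\begin{document}
\maketitle

\begin{abstract}
We determine how large the set of areas of minimal hypersurfaces with bounded area and index can be in a closed manifold of dimension between three and eight, allowing singularities, bubbling and convergence with multiplicity. This set has Minkowski dimension zero, and every compact set of positive numbers with Minkowski dimension zero is contained in such a set. We also prove that the densities of stable minimal hypercones in $\R^9$, and hence of area-minimizing ones, locally form a set of Minkowski dimension zero. No integrability or strict stability of tangent cones is assumed.
\end{abstract}

\section{Introduction and main results}

Let $(N,g)$ be a closed smooth Riemannian manifold of dimension $n+1\geq3$. A \emph{minimal hypersurface} is a smooth embedded hypersurface $M\subset N$ of finite area $|M|$ which is stationary in $N$ as a varifold and whose singular set $\sing M=\overline M\setminus M$ satisfies $\mathcal H^{n-2}(\sing M)=0$. We always take $M$ to be the whole regular part of $\overline M$, and write $A$ for its second fundamental form. The \emph{index} of $M$ is that of the second variation on compactly supported normal fields, and $M$ is \emph{stable} if the index is zero. We are interested in the sets of critical values
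\begin{equation}
 \mathcal A(N,\Lambda)=\{|M| : M\subset N\text{ minimal},\ |M|\leq\Lambda,\ \ind M\leq\Lambda\}.
\end{equation}
If $N$ is the round sphere, then $|M|/|\Sp^n|$ is the density of the cone over $M$. The possible areas thus also govern the possible densities at singular points.

Near a smooth closed minimal hypersurface the picture is classical. A Lyapunov--Schmidt reduction identifies the nearby minimal graphs with the critical points of a smooth function of finitely many variables \cite{Si83,Wh91}, so their areas form a null set by Sard's theorem. For analytic metrics, the {\L}ojasiewicz--Simon inequality \cite{Si83} shows that they all have the same area. Since stable hypercones in $\R^8$ have smooth links and satisfy curvature estimates \cite{SS}, their densities form a discrete set. This fact plays a basic role in the work of Simon \cite{Si95}, Edelen \cite{Ed} and Li--Wang \cite{LW}.

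The argument stops working in $\R^9$, where the links are hypersurfaces of $\Sp^8$ and may be singular. The same happens for hypersurfaces of bounded index in any $8$-manifold. Singular points can move, be smoothed out, or split into clusters at many scales. Moreover, a tangent cone with non-integrable Jacobi fields may be approached at a merely logarithmic rate \cite{AS}, so that the usual spaces of decaying functions do not contain all nearby solutions.

Much is known about the geometry of these degenerations, see \cite{Sh,CKM,BS} for $n\leq6$ and \cite{Ed} for $n=7$. For generic metrics in dimension eight, singularities were ruled out in \cite{LW}. These results do not control the set of areas for a given metric. To our knowledge, it was not known whether $\mathcal A(N^8,\Lambda)$, or the set of densities of area-minimizing hypercones in $\R^9$, can contain an interval. No classification of such cones is available, and in high dimensions new families continue to be found \cite{Cui,Zh}.

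We answer both questions. The analytic tool is a Sard theorem in Banach spaces whose constants depend polynomially on a stability constant. The geometric work consists in showing that, at accuracy $\eps$, this constant grows more slowly than every power of $1/\eps$.

\subsection{A quantitative Sard theorem in Banach spaces}

For a bounded set $Z\subset\R$, let $\Cov(Z,\eps)$ be the least number of intervals of length $\eps$ that cover $Z$. The set $Z$ has \emph{Minkowski dimension zero} if $\Cov(Z,\eps)=O(\eps^{-\delta})$ as $\eps\to0$ for every $\delta>0$. Its closure then has Hausdorff dimension zero.

\begin{theorem}\label{thm:abstract}
Let $X,Y$ be Banach spaces and let $B\subset X$ be the open ball of radius $2\eta\leq 2$ about $0$. Let $\E\in C^k(B,\R)$ and $F\in C^k(B,Y)$, $k\geq2$, have derivatives of orders $1,\dots,k$ bounded by $C_0$, and let $P\colon X\to\R^D$, $D\geq1$, be linear with $\|P\|\leq C_0$. Suppose that for some $K\geq1$ and $\eps\in(0,1)$, and for all $u,v\in B$,
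\begin{enumerate}[(i)]
 \item $\|\E'(u)\|\leq C_0(\|F(u)\|+\eps)$,
 \item $\|u-v\|\leq K\big(\|F(u)-F(v)\|+|P(u-v)|\big)$, and
 \item $F'(u)$ is a Fredholm operator of nonnegative index.
\end{enumerate}
Then $S=\{u:\|u\|\leq\eta,\ \|F(u)\|\leq\eps\}$ satisfies
\begin{equation}
 \Cov(\E(S),\eps)\leq C(D,k,\eta,C_0)\,K^{2D+1}\eps^{-D/k}.
\end{equation}
\end{theorem}

The map $F$ need not be a gradient of $\E$. We use the form of the Lyapunov--Schmidt reduction given by Dall'Acqua, Rupp, Sch\"atzle and Schlierf \cite{DRSS}, who build on \cite{Si83,Ch}. There the equation is tied to the energy only by a norm inequality, and one projects onto the range of its linearization. We keep track of the constants and apply Yomdin's theorem on near-critical values \cite{Yo} to the reduced function.

\subsection{Areas of minimal hypersurfaces and densities of cones}

Our main geometric result holds in all dimensions. It concerns hypersurfaces whose curvature concentrates at a bounded number of points.

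\begin{definition}
Let $\MM(N,\Lambda)$ be the set of pairs $(M,\pp)$, where $M\subset N$ is a minimal hypersurface and $\pp=(p_1,\dots,p_\ell)\in N^\ell$ with $1\leq\ell\leq\Lambda$, such that
\begin{equation}\label{eq:class}
 |M|\leq\Lambda,\qquad \sing M\subset\{p_1,\dots,p_\ell\},\qquad |A|(x)\dist(x,\pp)\leq\Lambda\quad\text{on }M.
\end{equation}
\end{definition}

The points may depend on $M$ and may be arbitrarily close to each other.

\begin{theorem}\label{thm:main}
For every $n\geq2$, every closed smooth $(N^{n+1},g)$ and every $\Lambda$, the set $\{|M|:(M,\pp)\in\MM(N,\Lambda)\}$ has Minkowski dimension zero.
\end{theorem}

To know an area up to an error $\eps$, it suffices to know the hypersurface above a scale that is a power of $\eps$. By the {\L}ojasiewicz--Simon inequality on the links, the hypersurface stays close to a fixed cone between any two consecutive members of a bounded list of scales. Recording this list costs only a power of $\log(1/\eps)$. Hypersurfaces with the same record, and with nearby shapes at the listed scales, are graphs over one another after the points $p_a$ have been moved. On the conical regions we use an arbitrarily small exponential weight, as in the theory of center manifolds. This replaces integrability and gives condition (ii) of Theorem~\ref{thm:abstract} with $K$ an arbitrarily small power of $1/\eps$.

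The first application identifies the possible size of $\mathcal A(N,\Lambda)$.

\begin{theorem}\label{thm:index}
Let $3\leq n+1\leq8$.
\begin{enumerate}[(i)]
 \item For every closed smooth $(N^{n+1},g)$ and every $\Lambda$, the set $\mathcal A(N,\Lambda)$ has Minkowski dimension zero.
 \item If $Z\subset(0,\infty)$ is compact and has Minkowski dimension zero, there is a smooth metric on $\Sp^n\times\Sp^1$ in which every element of $Z$ is the area of a stable minimal sphere.
\end{enumerate}
\end{theorem}

Part (ii) is an elementary consequence of a construction of smooth functions with prescribed critical values, see Bates--Norton \cite{BN}. The index bound in (i) is needed. Indeed, the Lawson surfaces $\xi_{1,m}\subset\Sp^3$ have area $8\pi-4\pi\log2/(m+1)+O(m^{-3})$ by \cite{HHT}, and these numbers form a set of Minkowski dimension $\frac12$.

The second application concerns cones. Let $\mathcal D_9$ be the set of densities of stable minimal hypercones $\mathbf C\subset\R^9$ with $\mathcal H^6(\sing\mathbf C)=0$. It contains the densities of all area-minimizing hypercones of multiplicity one.

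\begin{theorem}\label{thm:cones}
For every $\Lambda$, the set $\mathcal D_9\cap[1,\Lambda]$ has Minkowski dimension zero.
\end{theorem}

We do not prove that $\mathcal D_9$ is discrete. Our argument applies to all smooth ambient metrics, and for those the conclusion is optimal by Theorem~\ref{thm:index}(ii). Links with non-isolated singularities are not treated either.

\begin{corollary}
\begin{enumerate}[(i)]
 \item If $3\leq\dim N\leq8$, the area is constant on every family of minimal hypersurfaces of finite index that is connected in the varifold topology. The density is constant on every connected family of stable minimal hypercones in $\R^9$.
 \item The density of an area-minimizing boundary of any dimension $m\geq9$ belongs to $\mathcal D_9$ at all points of its support outside a set of Hausdorff dimension at most $m-9$.
\end{enumerate}
\end{corollary}
\begin{proof}
In (i), the values form a connected subset of a countable union of null sets. In (ii), outside a set of dimension at most $m-9$ some tangent cone has the form $\mathbf C\times\R^{m-8}$, by Almgren's stratification \cite{Wh97}. The factor $\mathbf C\subset\R^9$ is area-minimizing and has the same density.
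\end{proof}

Section~\ref{sec:abstract} contains the proof of Theorem~\ref{thm:abstract} and Section~\ref{sec:main} that of Theorem~\ref{thm:main}. Theorems~\ref{thm:index} and~\ref{thm:cones} are deduced in Section~\ref{sec:app}. Two auxiliary results are proved in the appendices.

\section{The quantitative Sard theorem in Banach spaces}\label{sec:abstract}

We need the following case of Yomdin's theorem \cite{Yo}, see also \cite{YC}.

\begin{theorem}[Yomdin]\label{thm:yomdin}
Let $e$ be a $C^k$ function on the closed unit ball of $\R^D$ whose derivatives of orders $1,\dots,k$ are bounded by $C'$. Then for all $\sigma>0$,
\[
 \Cov\big(e(\{|\nabla e|\leq\sigma\}),\sigma\big)\leq C(D,k,C')(1+\sigma^{-D/k}).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
All constants depend only on $D,k,\eta,C_0$. Give $Y\times\R^D$ the sum norm, put $G=(F,P)$, and fix $u_0\in S$. By (ii), $\|v\|\leq K\|G'(u_0)v\|$ for all $v\in X$. By (iii), the index of $G'(u_0)$ is at least $-D$. Hence its range $W$ is closed and has codimension at most $D$. Lifting an Auerbach basis of the quotient to vectors of norm at most $2$, we obtain a projection $\Pi$ onto $W$ with $\|\Pi\|\leq2D+1$. Thus
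\[
 R=G'(u_0)^{-1}\Pi\qquad\text{satisfies}\qquad RG'(u_0)=\mathrm{Id},\quad\|R\|\leq(2D+1)K.
\]
Let $r=c_1/K\leq\eta$ and define
\[
 \Psi(v)=r^{-1}R\big(G(u_0+rv)-G(u_0)\big),\qquad\|v\|<1.
\]
Then $\Psi(0)=0$ and $\Psi'(0)=\mathrm{Id}$. For small $c_1$, the derivatives of $\Psi$ of orders $2,\dots,k$ are bounded by $\frac12$. Therefore $\Psi$ is a diffeomorphism onto a set containing the open ball of radius $\frac12$. Its inverse is $2$-Lipschitz and has derivatives up to order $k$ bounded by $C$.

Choose $\varrho=c_2/K^2$ with $3K\varrho<r$ and $\|R\|\varrho<r/2$. If $\eps>\varrho$, the theorem follows from $\diam\E(S)\leq2C_0\eta$, so assume $\eps\leq\varrho$. For $y\in\R^D$ with $|y|\leq1$, set
\[
 U(y)=u_0+r\Psi^{-1}\big(r^{-1}R(0,\varrho y)\big),\qquad e(y)=\E(U(y)).
\]
The derivatives of $U$ and $e$ of orders $1,\dots,k$ are bounded by $C$.

Let $u\in S$ satisfy $|P(u-u_0)|\leq\varrho$, and put $y=P(u-u_0)/\varrho$. Then $\|u-u_0\|\leq3K\varrho<r$ by (ii), and
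\[
 \Psi\Big(\frac{u-u_0}r\Big)-\Psi\Big(\frac{U(y)-u_0}r\Big)=r^{-1}R\big(F(u)-F(u_0),0\big).
\]
It follows that $\|u-U(y)\|\leq CK\eps$. Together with (i), this gives
\[
 |\E(u)-e(y)|+|\nabla e(y)|\leq CK\eps.
\]
By Theorem~\ref{thm:yomdin} with $\sigma=CK\eps$, the values $\E(u)$ for all such $u$ are covered by $CK\eps^{-D/k}$ intervals of length $\eps$. Finally, $P(S)$ is covered by $CK^{2D}$ balls of radius $\varrho$ with centers in $P(S)$.
\end{proof}

\section{The areas of hypersurfaces with point concentration}\label{sec:main}

Fix $N$ and $\Lambda$, and write $\MM=\MM(N,\Lambda)$. After scaling $g$, we may assume that $N$ is isometrically embedded in some $\R^J$ with Euclidean diameter at most $1$. From now on distances are Euclidean, which only changes $\Lambda$ by a fixed factor. By repeating points, we may also assume that $\ell$ is the same for all members of $\MM$.

Every minimal hypersurface of $N$ has uniformly bounded generalized mean curvature in $\R^J$. By the monotonicity formula \cite[\S17]{SiGMT},
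\begin{equation}\label{eq:mono}
 \Theta_M(x,r)=e^{C_Nr}r^{-n}|M\cap B_r(x)|
\end{equation}
is nondecreasing in $r$. If $|M|\leq\Lambda$, it is bounded by a constant $C_1$ for $r\leq1$, and $|M\cap B_r(x)|\leq C_1r^n$ for all $r$.

\subsection{Marked scales and necks}

For $(M,\pp)\in\MM$, let $M[a,t]$ be the varifold of $e^t(M-p_a)$. Consider $(M_j,\pp_j)\in\MM$ and $t_j\geq0$. Along a subsequence, $M_j[a,t_j]$ converges to a varifold $V$, and each rescaled point of $\pp_j$ converges or tends to infinity. Away from the finitely many limit points, \eqref{eq:class}, the area bound, elliptic estimates and the maximum principle give \emph{smooth convergence with multiplicity}. That is, the support of $V$ is a smooth embedded hypersurface, and locally the rescaled $M_j$ consists of a bounded number of ordered graphs converging smoothly to it. If $t_j\to\infty$, then $V$ is stationary in a tangent space of $N$, which we identify with $\R^{n+1}$.

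Let $\mathcal L$ be the set of smooth closed embedded minimal hypersurfaces $\Sigma\subset\Sp^n$ with $|A|\leq\Lambda$ and $|\Sigma|\leq nC_1$. Each of them is connected, by Frankel's theorem, and has a unit normal $\nu_\Sigma$. In particular, limits in $\mathcal L$ have multiplicity one, and $\mathcal L$ is compact in the smooth topology. We write $\mathbf C(\Sigma)$ for the cone over $\Sigma$, and for a function $z$ on $\Sigma$ we put $\Sigma_z=\{\omega\cos z+\nu_\Sigma\sin z:\omega\in\Sigma\}$.

The {\L}ojasiewicz--Simon inequality \cite[Theorem 3]{Si83} states that for each $\Sigma\in\mathcal L$ there are $\theta\in(0,\frac12]$ and $\eta_0,C>0$ with
\begin{equation}\label{eq:LS}
 \big||\Sigma_z|-|\Sigma|\big|^{1-\theta}\leq C\|H_{\Sigma_z}\|_{L^2}\qquad\text{if }\|z\|_{C^3}\leq\eta_0,
\end{equation}
where $H$ is the mean curvature in $\Sp^n$. Hence the area takes finitely many values on $\mathcal L$. We fix $\tau>0$ smaller than the distance between any two distinct elements of the finite set
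\[
 \{\kappa|\Sigma|/n:\ \kappa\in\N_0,\ \Sigma\in\mathcal L\}\cap[0,C_1].
\]

\begin{definition}
Let $(M,\pp)\in\MM$ and put $m_{ab}=\lfloor-\log|p_a-p_b|\rfloor\in\N_0\cup\{\infty\}$. The set $\T_a\subset\N_0$ of \emph{marks} at $p_a$ consists of $0$, the finite numbers $m_{ab}$, and all $m\in\N_0$ with
\[
 \lfloor\Theta_M(p_a,e^{-m})/\tau\rfloor\neq\lfloor\Theta_M(p_a,e^{-m-1})/\tau\rfloor.
\]
\end{definition}

By monotonicity, $\#\T_a\leq\mu$ for an integer $\mu=\mu(N,\Lambda)$.

Near $p_a$ we use the orthogonal projection to $T_{p_a}N\cong\R^{n+1}$ as a chart centered at $p_a$, and write $t=-\log|x|$ in this chart. Along a sequence with converging centers, we choose converging identifications with $\R^{n+1}$. The \emph{polar graph} of a function $z(t,\omega)$ over $\Sigma$ is $\bigcup_te^{-t}\Sigma_{z(t,\cdot)}$.

\begin{proposition}\label{prop:neck}
Let $(M_j,\pp_j)\in\MM$ with $p_{j,a}$ convergent, and let $0\leq s_j\leq t_j$ satisfy $\dist([s_j,t_j],\T_a)\to\infty$. Suppose that $M_j[a,s_j]\to V$. Then $V=\kappa\,\mathbf C(\Sigma)$ for some $\kappa\in\N_0$ and $\Sigma\in\mathcal L$. For large $j$, the part of $M_j$ in $\{s_j\leq t\leq t_j\}$ consists of $\kappa$ polar graphs over $\Sigma$, of functions which tend to zero uniformly with all derivatives. Moreover, $M_j[a,t_j]\to V$.
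\end{proposition}

This is a version of Simon's uniqueness theorem \cite{Si83} on long finite annuli; compare the corresponding result in \cite{Ed}. A proof is included in Appendix~\ref{app:neck}.

\subsection{Selection of a large family of nearby hypersurfaces}

We prove Theorem~\ref{thm:main} by contradiction. For the rest of this section, assume that there are $\delta>0$, $\eps_j\to0$ and finite sets $\mathcal S_j\subset\MM$ with $\#\mathcal S_j\geq\eps_j^{-2\delta}$, such that the areas of distinct members of $\mathcal S_j$ differ by at least $\eps_j$. Put
\[
 h_j=\lceil\log(1/\eps_j)\rceil,\qquad b_0=4(\ell\mu+1),\qquad T_j^*=b_0h_j.
\]

\begin{lemma}\label{lem:select}
After passing to a subsequence and to subsets with $\#\mathcal S_j\geq\eps_j^{-\delta}$, the following hold.
\begin{enumerate}[(i)]
 \item The sets $\T_a\cap[0,T_j^*]$ and the numbers $\min\{m_{ab},T_j^*\}$ are the same for all members of $\mathcal S_j$.
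 \item Uniformly for $(M,\pp),(M',\pp')\in\mathcal S_j$, the vectors $q_a=p_a'-p_a$ satisfy $|q_a|=o(1)$, and $|q_a-q_b|=o(1)|p_a-p_b|$ whenever $m_{ab}<T_j^*$.
 \item If $(M_j,\pp_j),(M_j',\pp_j')\in\mathcal S_j$ and $0\leq t_j\leq T_j^*-h_j/2$, then every subsequence has a further subsequence along which $M_j[a,t_j]$ and $M_j'[a,t_j]$ have the same limit.
\end{enumerate}
\end{lemma}
\begin{proof}
The data in (i) take at most $(T_j^*+2)^{\ell\mu+\ell^2}$ values, and we keep the most frequent one. To each remaining member we assign the list consisting of the points $p_a$, the vectors $e^{m_{ab}}(p_b-p_a)$ with $m_{ab}<T_j^*$, and the varifolds $M[a,m]$ with $m\in\T_a\cap[0,T_j^*]$. Along a subsequence, all lists have the same format and lie in a fixed compact metric space. Divide this space into at most $h_j$ pieces whose diameters tend to zero, and keep the members in the most populated piece. In total we have lost a power of $h_j$ in cardinality. Along a further subsequence, all lists converge uniformly to a single one. This proves (i) and (ii).

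It also proves (iii) if $\dist(t_j,\T_a)$ is bounded along a subsequence. Otherwise, let $m_j$ be the last mark before $t_j$. Along a subsequence, $M_j[a,m_j]$ and $M_j'[a,m_j]$ have a common limit. Let $V$ be a tangent cone of this limit at the origin, possibly zero. By a diagonal argument there are $s_j\leq t_j$ with $s_j-m_j\to\infty$ such that both $M_j[a,s_j]$ and $M_j'[a,s_j]$ converge to $V$. Now apply Proposition~\ref{prop:neck} to both sequences.
\end{proof}

\subsection{Rewriting the problem in graph coordinates}

Choose a reference element $(M_j,\pp_j)\in\mathcal S_j$. We often drop the index $j$. Constants are independent of $j$, and all statements are meant for large $j$.

At least one of the intervals $[4ih,4(i+1)h)$, $0\leq i\leq\ell\mu$, contains no mark at any $p_a$. Fix such an $i$, which is positive because $0$ is a mark, and set
\[
 T=(4i+3)h,\qquad\text{so that}\qquad7h\leq T\leq T^*-h.
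\]
Each distance $|p_a-p_b|$ is either larger than $e^{-T+3h}$ or at most $e^{-T-h}$. The second alternative defines an equivalence relation on the indices, which is the same for all members of $\mathcal S_j$. Let $I$ be a set of representatives; we may assume that it does not depend on $j$. Define
\[
 \rho(x)=\Big(\sum_{a\in I}|x-p_a|^{-2}\Big)^{-1/2},
\]
and let $\Omega=\Omega_j$ be obtained from $M_j$ by deleting the regions $\{t>T\}$ in the charts around $p_a$, $a\in I$. On $\Omega$ the function $\rho$ is comparable to $\dist(\cdot,\pp)$, and $|D^m\rho|\leq C_m\rho^{1-m}$. We further put
\[
 \T=\{T\}\cup\bigcup_a(\T_a\cap[0,T]),\qquad d(x)=\dist(-\log\rho(x),\T).
\]

Pass to a subsequence such that $\#\T$ is constant and each gap between consecutive elements of $\T$ has bounded length or length tending to infinity. We may also assume that $M_j[a,\cdot]$ converges at the midpoint of each long gap, for each $a$. Proposition~\ref{prop:neck} then provides a \emph{finite} set $\mathcal L_0\subset\mathcal L$ with the following two properties.
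\begin{enumerate}
 \item[(N1)] If $x_j\in\Omega_j$ and $d(x_j)\to\infty$, then along a subsequence the sheet through $x_j$ is a polar graph over some $\Sigma\in\mathcal L_0$, on $t$-intervals centered at $t(x_j)$ whose lengths tend to infinity. The graph function tends to zero and $e^t\rho$ tends to a positive constant, with all derivatives.
 \item[(N2)] For $a\in I$, the same holds uniformly on each sheet in $\{T-2h\leq t\leq T+h/2\}$, with $e^t\rho\to1$.
\end{enumerate}
By \eqref{eq:class} and (N2), $\Omega$ with the metric $\hat g=\rho^{-2}g$ is a compact manifold, possibly with boundary, of uniformly bounded geometry. Fix $\alpha\in(0,1)$. The norm of $C^{m,\alpha}(\Omega)$ is the supremum of the H\"older norms on the unit balls $\hat B(x)$ of $\hat g$. We use it for sections of the normal line bundle of $M_j$ in $N$.

To move the points $p_a$, let $\mathcal Q$ be the space of tuples $q=(q_a)_{a\in I}$ in $\R^J$ with the norm
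\[
 \|q\|=\max_a|q_a|+\max_{a\neq b}\frac{|q_a-q_b|}{|p_a-p_b|}.
\]
We extend $q$ by Shepard's interpolation formula \cite{Shep},
\[
 V_q=\sum_{a\in I}w_aq_a,\qquad w_a(x)=\frac{\rho(x)^2}{|x-p_a|^2}.
\]
Here $\sum_aw_a=1$ and $|D^mw_a|\leq C_m\rho^{-m}w_a$. If $p_b$ is a representative nearest to $x$, then $|q_a-q_b|\leq2\|q\||x-p_a|$. Differentiating $V_q-q_b=\sum_aw_a(q_a-q_b)$, we find
\begin{equation}\label{eq:V}
 |V_q|\leq\|q\|,\qquad|D^mV_q|\leq C_m\|q\|\rho^{1-m}\quad(m\geq1).
\end{equation}
Let $\pi$ be the nearest point projection onto $N$, and put $\Phi_q(x)=\pi(x+V_q(x))$. By \eqref{eq:V}, the Lipschitz constant of $\Phi_q-\mathrm{id}$ on $N$ is at most $C\|q\|$. So for small $q$, the map $\Phi_q$ is a bi-Lipschitz homeomorphism of $N$ and a local diffeomorphism away from the $p_a$.

For small $(q,u)\in\mathcal Q\times C^{2,\alpha}(\Omega)$, consider the immersion
\[
 f_{q,u}\colon\Omega\to N,\qquad f_{q,u}(x)=\Phi_q\big(\pi(x+\rho(x)u(x))\big).
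\]
Let $\E(q,u)$ be its area and $H_{q,u}$ its mean curvature vector in $N$. Let $F(q,u)(x)$ be the orthogonal projection of $\rho(x)H_{q,u}(x)\in\R^J$ onto the normal line of $M_j$ at $x$. Then
\[
 Lv:=D_uF(0,0)v=\rho\big(\Delta+|A|^2+\mathrm{Ric}(\nu,\nu)\big)(\rho v).
\]
In (N1) the coefficients of $L$ converge smoothly to those of a positive multiple of
\begin{equation}\label{eq:model}
 L_\Sigma=\partial_t^2-n\partial_t+\Delta_\Sigma+|A_\Sigma|^2+n-1,
\end{equation}
and in (N2) to those of $L_\Sigma$ itself. If $\mu_i$ are the eigenvalues of $-(\Delta_\Sigma+|A_\Sigma|^2+n-1)$, the indicial roots of $L_\Sigma$ are
\begin{equation}\label{eq:roots}
 \gamma_i^\pm=\tfrac n2\pm\sqrt{\tfrac{n^2}4+\mu_i}.
\end{equation}
We call $\lambda\in(0,1)$ \emph{admissible} if neither $\lambda$ nor $-\lambda$ is the real part of an indicial root for some $\Sigma\in\mathcal L_0$. All but finitely many $\lambda\in(0,1)$ are admissible.

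\begin{lemma}\label{lem:smooth}
On a ball of fixed radius in $\mathcal Q\times C^{2,\alpha}(\Omega)$, the maps $\E$ and $F$ are smooth with values in $\R$ and $C^{0,\alpha}(\Omega)$, and each of their derivatives is bounded independently of $j$. Moreover,
\begin{equation}\label{eq:first}
 \|\E'(q,u)\|\leq C\big(\|F(q,u)\|+\eps_j\big).
\end{equation}
If $(q,u)$ and $(q',u')$ lie in this ball and have norm at most $\eta$, then for all $x\in\Omega$,
\begin{equation}\label{eq:secant}
 \|F(q,u)-F(q',u')-L(u-u')\|_{C^{0,\alpha}(\hat B(x))}\leq C\eta\|u-u'\|_{C^{2,\alpha}(\hat B(x))}+C\|q-q'\|.
\end{equation}
\end{lemma}
\begin{proof}
Fix $x_0\in\Omega$ and put $\rho_0=\rho(x_0)$. For $x$ near $x_0$, write $x'=\pi(x+\rho u)$ and
\[
 y=\rho_0^{-1}\big(x'-x_0+V_q(x')-V_q(x_0)\big).
\]
Then
\[
 \rho_0^{-1}\big(f_{q,u}(x)-\Phi_q(x_0)\big)=\int_0^1D\pi\big(x_0+V_q(x_0)+s\rho_0y\big)y\,ds.
\]
By \eqref{eq:V}, the right-hand side is a function of $q$, of $u(x)$ and of the $\hat g$-coordinates of $x$, all of whose derivatives are uniformly bounded. Hence $F(q,u)$ and the Jacobian of $f_{q,u}$ relative to $M_j$ are uniformly smooth functions of these coordinates, of $q$, and of the $2$-jet of $u$. Since $|\Omega|\leq\Lambda$, this gives the derivative bounds and \eqref{eq:secant}.

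The normal line of $f_{q,u}$ is close to that of $M_j$, so $\rho|H_{q,u}|\leq2|F(q,u)|$. A variation of $(q,u)$ of norm one moves $f_{q,u}$ with bounded velocity. The first variation formula thus yields
\[
 \|\E'(q,u)\|\leq C\|F(q,u)\|\int_\Omega\rho^{-1}\,d\mathcal H^n+C\mathcal H^{n-1}(\partial\Omega).
\]
The integral is bounded by \eqref{eq:mono}, since $n\geq2$. The last term is at most $Ce^{-(n-1)T}\leq C\eps_j$.
\end{proof}

Next we show that these coordinates capture all of $\mathcal S_j$.

\begin{proposition}\label{prop:graph}
For every $(M',\pp')\in\mathcal S_j$ there is $(q,u)$ with
\[
 F(q,u)=0,\qquad\big|\E(q,u)-|M'|\big|\leq C\eps_j,\qquad\|q\|+\|u\|_{C^{2,\alpha}}=o(1),
\]
uniformly on $\mathcal S_j$.
\end{proposition}
\begin{proof}
Put $q_a=p_a'-p_a$ and $M''=\Phi_q^{-1}(M')$. Then $\|q\|=o(1)$ by Lemma~\ref{lem:select}(ii), and $\Phi_q(p_a)=p_a'$. Consider any points $x_j\in N$ with $\rho(x_j)\geq e^{-T}/2$, and rescale by $1/\rho(x_j)$ about a nearest representative $p_a$, and about $p_a'$ in the target. By \eqref{eq:V}, the rescaled maps $\Phi_q$ converge smoothly to the identity near $x_j$. Lemma~\ref{lem:select}(iii) therefore gives:
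\begin{quote}
$(*)$ Along a subsequence, the rescalings of $M_j$ and $M''$ converge smoothly near $x_j$ to the same hypersurface, with the same multiplicities.
\end{quote}

It remains to match the sheets consistently. For $x\in\Omega$ and a unit normal $\nu$ at $x$, consider the curve $s\mapsto\pi(x+s\rho(x)\nu)$, $|s|\leq c$. Disjoint sheets of bounded curvature that come close to each other are almost parallel. So by the area bound and $(*)$, we can fix $c>0$ and $k_0$ such that this curve crosses each of $M_j$ and $M''$ at most $k_0$ times, with angles bounded away from zero.

Let $c'=c/(100k_0)$. Choose $s_0\in(c',c-c')$ such that no crossing has parameter within $c'$ of $\pm s_0$. By $(*)$ and a contradiction argument, $M_j$ and $M''$ have equally many crossings in $[-s_0,s_0]$, and the increasing bijection between them moves each parameter by $o(1)$. This holds uniformly in $x$, $s_0$ and $M'$. Let $s(x)$ be the image of the crossing $0$, and put $u(x)=s(x)\nu$.

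The bijection for a larger choice of $s_0$ restricts to the one for a smaller choice, because of the gaps at $\pm s_0$. Hence $u(x)$ depends neither on $s_0$ nor on the sign of $\nu$. In the situation of $(*)$, the construction matches the sheets of $M_j$ converging to a given leaf, in order, with the sheets of $M''$ converging to that leaf. Thus $u$ is smooth, $\|u\|_{C^{2,\alpha}}=o(1)$, and $x\mapsto\pi(x+\rho u)$ embeds $\Omega$ into $M''$ with image containing $M''\cap\{\rho\geq2e^{-T}\}$. It follows that $F(q,u)=0$. By \eqref{eq:mono}, the part of $M'$ not covered by $f_{q,u}$ has area at most $Ce^{-nT}\leq C\eps_j$.
\end{proof}

The boundary values of these sections range over an infinite dimensional space. We remove them at the cost of an error of size $\eps_j$ in the equation.

\begin{proposition}\label{prop:dirichlet}
For every $(M',\pp')\in\mathcal S_j$ there is $(q,\tilde u)$ with $\tilde u|_{\partial\Omega}=0$ and
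\[
 \|F(q,\tilde u)\|+\big|\E(q,\tilde u)-|M'|\big|\leq C\eps_j,\qquad\|q\|+\|\tilde u\|_{C^{2,\alpha}}=o(1),
\]
uniformly on $\mathcal S_j$.
\end{proposition}
\begin{proof}
Take $(q,u)$ from Proposition~\ref{prop:graph} and fix an admissible $\lambda\in(\frac12,1)$. By (N2), each component of $\partial\Omega$ has a collar $[T-2h,T]\times\Sigma$, on which normal sections can be regarded as functions. On this collar we use H\"older norms with the weight $e^{\lambda(T-t)}\geq1$. By Lemma~\ref{lem:cyl}, the operator $v\mapsto(L_\Sigma v,v|_{t=T})$ has a uniformly bounded right inverse $\mathcal R$ in these norms.

The map $v\mapsto L_\Sigma v-F(q,u+v)$ vanishes at $v=0$. By \eqref{eq:secant} and (N2), its Lipschitz constant on the weighted ball of radius $r$ is at most $Cr+o(1)$. Hence
\[
 v\mapsto\mathcal R\big(L_\Sigma v-F(q,u+v),\,-u|_{t=T}\big)
\]
is a contraction of a ball of radius $o(1)$. Its fixed point satisfies $F(q,u+v)=0$ on the collar and $u+v=0$ at $t=T$.

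Let $\chi(t)$ be a cutoff function with bounded derivatives that vanishes near $T-2h$ and equals $1$ for $t\geq T-2h+1$. Put $\tilde u=u+\chi v$ on each collar and $\tilde u=u$ elsewhere. Then $F(q,\tilde u)$ is supported in $\{T-2h\leq t\leq T-2h+1\}$, where the $C^{2,\alpha}$ norm of $v$ is at most $Ce^{-2\lambda h}\leq C\eps_j$. The area changes by at most a constant times the area of the collars, which is $O(e^{-n(T-2h)})=O(\eps_j)$.
\end{proof}

\subsection{The stability estimate}

Let $C_0^{2,\alpha}(\Omega)$ be the subspace of sections vanishing on $\partial\Omega$. For $\lambda>0$, define
\[
 \|v\|_{m,\lambda}=\sup_{x\in\Omega}e^{-\lambda d(x)}\|v\|_{C^{m,\alpha}(\hat B(x))}.
\]
Since $0\leq d\leq b_0h_j+C$, we have
\begin{equation}\label{eq:loss}
 \|v\|_{m,\lambda}\leq\|v\|_{C^{m,\alpha}}\leq C\eps_j^{-b_0\lambda}\|v\|_{m,\lambda}\qquad(0<\lambda<1).
\end{equation}
It is essential that the dimension $D_0$ in the next statement does not depend on $\lambda$.

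\begin{proposition}\label{prop:linear}
Fix an admissible $\lambda_0$. There are $D_0\in\N$ and uniformly bounded linear maps $P_0\colon C_0^{2,\alpha}(\Omega_j)\to\R^{D_0}$ such that, for every admissible $\lambda\leq\lambda_0$ and all $j\geq j(\lambda)$,
\begin{equation}\label{eq:linear}
 \|v\|_{2,\lambda}\leq C_\lambda\big(\|Lv\|_{0,\lambda}+|P_0v|\big)\qquad\text{for all }v\in C_0^{2,\alpha}(\Omega_j).
\end{equation}
\end{proposition}
\begin{proof}
We first claim that for each admissible $\lambda$ there are $R_\lambda$ and $C_\lambda$ such that, for large $j$,
\begin{equation}\label{eq:compact}
 \|v\|_{2,\lambda}\leq C_\lambda\Big(\|Lv\|_{0,\lambda}+\sup_{\{d\leq R_\lambda\}}|v|\Big).
\end{equation}
Otherwise, along a subsequence there are $R_j\to\infty$ and $v_j$ with $\|v_j\|_{2,\lambda}=1$, $\|Lv_j\|_{0,\lambda}\to0$ and $\sup_{\{d\leq R_j\}}|v_j|\to0$. The function $d$ is uniformly Lipschitz for $\hat g$. So the interior and boundary Schauder estimates give points $x_j$ with $e^{-\lambda d(x_j)}|v_j(x_j)|\geq c>0$, and necessarily $d(x_j)\to\infty$.

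Use (N1) and translate $t$ so that $t(x_j)=0$. A subsequence of $e^{-\lambda d(x_j)}v_j$ converges to a nonzero solution of $L_\Sigma v=0$ on $\R\times\Sigma$, with $\Sigma\in\mathcal L_0$. We may assume that an element of $\T$ nearest to $-\log\rho(x_j)$ always lies on the same side of it. If it lies to the left, then $d-d(x_j)\leq t+o(1)$ on compact sets, and so $|v|\leq e^{\lambda t}$ on the whole cylinder. If it lies to the right, then $|v|\leq e^{-\lambda t}$. Each Fourier coefficient of $v$ solves an ordinary differential equation with characteristic roots \eqref{eq:roots}. As $\lambda$ is admissible, no nonzero solution obeys such a bound on all of $\R$. This contradiction proves \eqref{eq:compact}.

The set $\{d\leq R_{\lambda_0}+1\}$ has bounded $\hat g$-volume, by \eqref{eq:mono} and the bound on $\#\T$. So for each fixed small $\sigma>0$, the set $\{d\leq R_{\lambda_0}\}$ contains a $\sigma$-net of bounded cardinality. Let $P_0v$ be the list of values of $v$ on this net, padded with zeros to a fixed length $D_0$. Then
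\[
 \sup_{\{d\leq R_{\lambda_0}\}}|v|\leq|P_0v|+C\sigma e^{\lambda_0R_{\lambda_0}}\|v\|_{2,\lambda_0}.
\]
For small $\sigma$, the last term can be absorbed in \eqref{eq:compact}, which gives \eqref{eq:linear} for $\lambda=\lambda_0$. If $\lambda<\lambda_0$, that case implies
\[
 \sup_{\{d\leq R_\lambda\}}|v|\leq e^{\lambda_0R_\lambda}\|v\|_{2,\lambda_0}\leq C_\lambda\big(\|Lv\|_{0,\lambda}+|P_0v|\big),
\]
and we conclude by \eqref{eq:compact}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X=\mathcal Q\times C_0^{2,\alpha}(\Omega_j)$ and $Y=C^{0,\alpha}(\Omega_j)$. An Auerbach basis identifies $\mathcal Q$ with a Euclidean space, with distortion bounded in terms of $\dim\mathcal Q\leq\ell J$. Put $P(q,u)=(q,P_0u)\in\R^D$, where $D=\dim\mathcal Q+D_0$. Now choose an admissible $\lambda\leq\lambda_0$ and $k\geq2$ such that
\begin{equation}\label{eq:choice}
 (2D+1)b_0\lambda+D/k<\delta.
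\end{equation}

Take $\eta>0$ so small, depending on $C_\lambda$ but not on $j$, that the first term on the right of \eqref{eq:secant} can be absorbed in \eqref{eq:linear}. For $\xi=(q,u)$ and $\xi'=(q',u')$ in the ball of radius $2\eta$ of $X$, we obtain
\[
 \|u-u'\|_{2,\lambda}\leq C\big(\|F(\xi)-F(\xi')\|+|P(\xi-\xi')|\big).
\]
By \eqref{eq:loss}, condition (ii) of Theorem~\ref{thm:abstract} holds with $K=C\eps_j^{-b_0\lambda}$. Lemma~\ref{lem:smooth} gives the derivative bounds and condition (i), with $\eps=C\eps_j$. The operator $D_uF(\xi)$ is a second order elliptic operator on a line bundle with Dirichlet conditions, so it has index zero. Thus $F'(\xi)$ has index $\dim\mathcal Q$, which is (iii).

By Proposition~\ref{prop:dirichlet}, the area of each member of $\mathcal S_j$ lies within $C\eps_j$ of the set $\E(S)$ in Theorem~\ref{thm:abstract}. These areas are $\eps_j$-separated. Therefore
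\[
 \eps_j^{-\delta}\leq\#\mathcal S_j\leq C\eps_j^{-(2D+1)b_0\lambda-D/k},
\]
which contradicts \eqref{eq:choice} as $j\to\infty$.
\end{proof}

\section{Bounded index and stable cones}\label{sec:app}

We use the compactness theorem of Schoen and Simon \cite{SS} in the following form. Consider stable two-sided $m$-dimensional minimal hypersurfaces in an open subset of $\R^{m+1}$, for metrics converging smoothly to the Euclidean one. Assume that their singular sets are $\mathcal H^{m-2}$-null and their areas are locally bounded. Then a subsequence converges as varifolds. The support of the limit is smooth outside a closed set of Hausdorff dimension at most $m-7$, which is empty if $m\leq6$, and away from that set the convergence is smooth with multiplicity. Two-sidedness is automatic in the simply connected domains used below, since removing the singular set leaves them simply connected.

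\subsection{A curvature estimate away from finitely many points}

For bounded index, estimates of the following type are part of the structure theory in \cite{CKM,Ed}. We give a direct proof that also covers links of stable cones. It uses a pigeonhole argument over scales, as in \cite{CN}.

\begin{proposition}\label{prop:curv}
Let $M\subset N$ be a minimal hypersurface with $|M|\leq\Lambda$. Assume that either
\begin{enumerate}[(a)]
 \item $n\leq7$ and $\ind M\leq\Lambda$, or
 \item $N=\Sp^8$ and the cone over $M$ is stable in $\R^9$.
\end{enumerate}
Then $(M,\pp)\in\MM(N,\Lambda')$ for some $\pp$, where $\Lambda'=\Lambda'(N,\Lambda)$.
\end{proposition}
\begin{proof}
For $x\in M$, let $r(x)$ be the supremum of all $r\leq1$ such that $B_r(x)$ misses $\sing M$ and $|A|\leq1/r$ on $M\cap B_r(x)$.

\emph{Step 1.} There is $\beta=\beta(N,\Lambda)\in(0,1)$ with the following property. Let $x,y\in M$ and $0<s=|x-y|\leq\beta^2$. Suppose that
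\[
 \Theta_M(x,s/\beta)-\Theta_M(x,\beta s)\leq\beta,
\]
and, in case (a), that $M$ is stable in $B_{s/\beta}(x)\setminus\overline B_{\beta s}(x)$. Then $r(y)\geq\beta s$.

If not, take counterexamples with $\beta_j\to0$ and rescale by $1/s_j$ about $x_j$. A subsequence converges to a stationary integral varifold $V$ in $\R^{n+1}$ with constant area ratio, which is therefore a cone. In case (a), the singular set of $V$ outside the origin has dimension at most zero by \cite{SS}. It is invariant under dilations, hence empty. In case (b), we apply \cite{SS} to the rescalings of the stable cones about $x_j$. They converge to $V\times\R$, whose singular set has dimension at most one. Again $V$ is smooth outside the origin. In both cases the convergence is smooth with multiplicity away from the origin. So $r(y_j)/s_j$ is bounded below, a contradiction.

\emph{Step 2.} If $S\subset M$ is finite and the closed balls $\overline B_{r(x)/\beta}(x)$, $x\in S$, are disjoint, then $\#S\leq C(N,\Lambda)$.

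Every bounded subset of $\R^J$ can be split into $C_J$ subsets of at most one eighth of its diameter. Hence there are sets $S=S_0\supset S_1\supset\dots\supset S_m$, each with at least two points, such that $\diam S_{i+1}\leq\frac18\diam S_i$ and $m\geq c\log\#S-C$. Fix $x\in S_m$ and choose $y_i\in S_i$ with $s_i=|y_i-x|\geq\frac12\diam S_i$. Then $s_{i+1}\leq s_i/4$.

The annuli $B_{s_i/\beta}(x)\setminus\overline B_{\beta s_i}(x)$ thus fall into a bounded number of disjoint families. Only boundedly many $s_i$ exceed $\beta^2$. Among the others, each family contains at most $C_1/\beta$ annuli that violate the density condition of Step 1 and, in case (a), at most $\Lambda$ unstable ones. If $m$ is large, Step 1 applies to some pair $x,y_i$. Then $x\in\overline B_{r(y_i)/\beta}(y_i)$, which contradicts disjointness.

\emph{Step 3.} Fix a small $\sigma>0$. Choose points of $\{r\geq\sigma\}$ successively, so that the ball of each new point is disjoint from the earlier balls and its radius is at most twice the infimum of the radii still available. By Step 2, the process stops after a bounded number of steps, with a tuple $\pp_\sigma$. If $r(x)\geq\sigma$, the first chosen ball that meets the ball of $x$ has at most twice its radius. Thus $\dist(x,\pp_\sigma)\leq3r(x)/\beta$.

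Let $\sigma\to0$ and pass to a convergent subsequence of the tuples. The limit $\pp$ satisfies $\dist(x,\pp)\leq3r(x)/\beta$ on all of $M$. Since $|A|(x)\leq1/r(x)$ and $r(x)\leq\dist(x,\sing M)$, this gives \eqref{eq:class}.
\end{proof}

\subsection{The sets of areas and densities}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Part (i) follows from Proposition~\ref{prop:curv}(a) and Theorem~\ref{thm:main}.

For (ii), let $(a_i,a_i+l_i)$, $i\geq1$, be the bounded components of $\R\setminus Z$, ordered so that $l_1\geq l_2\geq\cdots$. The points $a_1,\dots,a_i$ of $Z$ are $l_i$-separated. Hence $l_i=O(i^{-m})$ for every $m$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put
\[
 x(y)=\sum_{a_i<y}i^{-2},\qquad f(x)=\min Z+\sum_il_i\,\chi\big(i^2(x-x(a_i))\big).
\]
The series for $f$ converges with all derivatives. For $y\in Z$, the point $x(y)\in[0,2)$ lies in none of the intervals $(x(a_i),x(a_i)+i^{-2})$. So all derivatives of $f$ vanish at $x(y)$. Since $Z$ is a null set,
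\[
 f(x(y))=\min Z+\sum_{a_i<y}l_i=y.
\]
Extend $f|_{[-1,2]}$ to a positive smooth periodic function, and consider the metric $dx^2+(f/|\Sp^n|)^{2/n}g_{\Sp^n}$. The slice at $x(y)$ has area $y$, is totally geodesic, and satisfies $\mathrm{Ric}(\nu,\nu)=0$. It is therefore minimal and stable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cones}]
The link $M\subset\Sp^8$ of a stable cone with density at most $\Lambda$ is a minimal hypersurface with $\mathcal H^5(\sing M)=0$ and $|M|\leq\Lambda|\Sp^7|$. The density equals $|M|/|\Sp^7|$. Apply Proposition~\ref{prop:curv}(b) and Theorem~\ref{thm:main}.
\end{proof}

\appendix

\section{The Jacobi operator on a cylinder}

We recall the basic isomorphism theorem for translation invariant elliptic operators, see \cite{MP}, and \cite{LM} for the Sobolev version. If $\lambda$ is not the real part of an indicial root, then
\begin{equation}\label{eq:iso}
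 L_\Sigma\colon e^{\lambda t}C^{2,\alpha}(\R\times\Sigma)\to e^{\lambda t}C^{0,\alpha}(\R\times\Sigma)
\end{equation}
is an isomorphism.

\begin{lemma}\label{lem:cyl}
Let $\Sigma\in\mathcal L_0$, let $\lambda$ be admissible, and let $S\geq2$. The operator
\[
 e^{\lambda t}C^{2,\alpha}([-S,0]\times\Sigma)\to e^{\lambda t}C^{0,\alpha}([-S,0]\times\Sigma)\times C^{2,\alpha}(\Sigma),\qquad v\mapsto(L_\Sigma v,v|_{t=0}),
\]
has a right inverse whose norm is bounded independently of $S$.
\end{lemma}
\begin{proof}
Extend the right-hand side to $\R\times\Sigma$ by reflecting at both ends and cutting off, and solve by \eqref{eq:iso}. It remains to solve $L_\Sigma v=0$ with given boundary values $b=\sum b_i\phi_i$, where the $\phi_i$ are orthonormal eigenfunctions for the eigenvalues $\mu_i$. Take
\[
 v=\sum_ib_i\operatorname{Re}(e^{\gamma_i^+t})\phi_i,\qquad t\leq0.
\]
Since $\operatorname{Re}\gamma_i^+\geq n/2>\lambda$, we have $\|v(t)\|_{L^2}\leq e^{\lambda t}\|b\|_{L^2}$. Interior and boundary elliptic estimates give the bound in $e^{\lambda t}C^{2,\alpha}$.
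\end{proof}

\section{Proof of Proposition~\ref{prop:neck}}\label{app:neck}

Since $0$ is a mark, $s_j\to\infty$. Let $V'$ be a subsequential limit of $M_j[a,t_j']$ with $t_j'\in[s_j,t_j]$. All rescaled points of $\pp_j$ tend to $0$ or to infinity, because the finite $m_{ab}$ are marks. So $V'$ is smooth outside the origin, with $|A|\leq\Lambda/|x|$. Its tangent cones at zero and at infinity are thus of the form $\kappa\,\mathbf C(\Sigma)$, with $\kappa\in\N_0$ and $\Sigma\in\mathcal L$. Their area ratios differ by at most $\tau$, by the definition of the marks, and hence agree. By the monotonicity formula, $V'$ is itself such a cone. For the same reason, its area ratio equals that of $V$.

If $V=0$, all these limits vanish, and $M_j$ misses the annulus for large $j$ by monotonicity. So let $V=\kappa\,\mathbf C(\Sigma)$ with $\kappa\geq1$, and fix a small $\eta_0$ for which \eqref{eq:LS} holds. Let $t_j'\in[s_j,t_j]$ be maximal such that $M_j\cap\{s_j-3\leq t\leq t_j'+3\}$ consists of $\kappa$ polar graphs over $\Sigma$ with $C^3$ norm at most $\eta_0$. By the first paragraph, each graph function $z$ has uniformly bounded derivatives of all orders, and $\partial_tz\to0$ uniformly. We claim that
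\begin{equation}\label{eq:length}
 \int_{s_j}^{t_j'}\|\partial_tz\|_{L^2(\Sigma)}\,dt\to0.
\end{equation}
Given this, $\sup_t\|z(t)\|_{L^2}\to0$, and by interpolation $z\to0$ with all derivatives. Then $M_j[a,t_j']\to V$, so the graphs extend beyond $t_j'+3$ with small norm. Maximality forces $t_j'=t_j$, and the proposition follows.

To prove \eqref{eq:length}, fix one sheet. In the chart, the metric differs from the Euclidean one by $O(|x|^2)$, with the corresponding bounds on derivatives. Hence $z$ satisfies $\mathcal M(z)=O(e^{-2t})$ in every $C^m$. Here $\mathcal M$ is $|x|$ times the Euclidean mean curvature of the polar graph. It is a quasilinear elliptic operator with no explicit dependence on $t$, and it reduces to $H_{\Sigma_z}$ if $z$ does not depend on $t$. Differentiating in $t$, we see that $\partial_tz$ solves a linear uniformly elliptic equation with right-hand side $O(e^{-2t})$. For $t\in[s_j-1,t_j'+1]$, put
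\[
 \zeta(t)^2=\int_{t-1}^{t+1}\big(\|\partial_tz(s)\|_{L^2}^2+e^{-2s}\big)\,ds.
\]
Then $\zeta\to0$ uniformly, and interior estimates give
\begin{equation}\label{eq:slice}
 \|\partial_tz(t)\|_{L^2}+\|H_{\Sigma_{z(t)}}\|_{L^2}\leq C\zeta(t).
\end{equation}

Let $x^\top$ and $x^\perp$ be the Euclidean tangential and normal parts of the position vector along the sheet. The quotient $|x^\perp|/|x|$ is comparable to $|\partial_tz|$. So the flux through the slice at $t$ satisfies
\[
 \varphi(t):=e^{nt}\int_{e^{-t}\Sigma_{z(t)}}|x^\top|\,d\mathcal H^{n-1}=|\Sigma_{z(t)}|+O(\|\partial_tz(t)\|_{L^2}^2).
\]
The tangential divergence of $x/|x|^n$ is $n|x^\perp|^2/|x|^{n+2}$. By the divergence theorem, for $t<t'$,
\[
 \varphi(t)-\varphi(t')=n\int_{\{e^{-t'}<|x|<e^{-t}\}}\frac{|x^\perp|^2}{|x|^{n+2}}\,d\mathcal H^n+O\Big(\int_t^{t'}e^{-2s}\,ds\Big),
\]
where the first integral is over the sheet. For a large constant $C_2$, the function $G(t)=\varphi(t)-|\Sigma|+C_2e^{-2t}$ is therefore decreasing, and
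\[
 c\,\zeta(t)^2\leq G(t-1)-G(t+1)\leq C\zeta(t)^2.
\]
By \eqref{eq:LS}, \eqref{eq:slice} and $2(1-\theta)\geq1$, we have $|G(t)|^{1-\theta}\leq C\zeta(t)$. In view of the last display, $|G|^{1-\theta}\leq C\zeta(t)$ holds on all of $[t-1,t+1]$. In particular $G\to0$ uniformly. With $\psi(y)=\operatorname{sign}(y)|y|^\theta$, we obtain
\[
 \psi(G(t-1))-\psi(G(t+1))\geq\frac{\theta\,\big(G(t-1)-G(t+1)\big)}{\sup_{[t-1,t+1]}|G|^{1-\theta}}\geq c\,\zeta(t).
\]
Integrating over $[s_j,t_j']$ gives $\int\zeta\leq C\sup|G|^\theta\to0$. By \eqref{eq:slice}, this proves \eqref{eq:length}.\qed

\end{document}
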